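\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Tug-of-war with small noise]{Tug-of-war with small noise and the optimal regularity of $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equations that arise when a small noise is added to tug-of-war. We prove that, in every dimension, the optimal H\"older exponent of the gradient of $p$-harmonic functions tends to $1/3$ as $p\to\infty$, and that the $C^{p'}$ conjecture holds for all large $p$. Both results rest on a $C^{1,\alpha}$ estimate which is uniform as the noise vanishes and allows a running payoff.
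\end{abstract}

\section{Introduction}

\subsection{Background and previous results}
In the tug-of-war game of \cite{PSSW}, a fair coin decides which of two players moves a token, and one player pays the other a running payoff $f$ at every step. For small steps the game leads to the equation $-|Du|^{-2}\Delta_\infty u=f$, where $\Delta_\infty u=\sum u_{x_i}u_{x_j}u_{x_ix_j}$. Antunovi\'c, Peres, Sheffield and Somersille \cite{APSS} used the game without terminal states to construct Lipschitz solutions with vanishing Neumann condition. If each move is followed by a random displacement, as in \cite{PS}, the equation becomes
\begin{equation}\label{eq:main}
-|Du|^{-2}\Delta_\infty u-\epsilon\Delta u=f,\qquad \epsilon=\frac1{p-2}.
\end{equation}
For $f=0$ its solutions are the $p$-harmonic functions. A basic question about this family is how much more than Lipschitz regularity its solutions have, particularly when the noise is small.

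For finite $p$, the gradient of a $p$-harmonic function in $\R^d$ is locally H\"older continuous \cite{Ur,DB,To}. Let $\alpha^*(d,p)$ be the supremum of the exponents valid for all such functions. For $p>2$, Iwaniec and Manfredi \cite{IM} found
\begin{equation}\label{eq:IM}
\alpha^*(2,p)=\frac16\Big(1+\frac1{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\,\Big),
\end{equation}
which tends to $1/3$. For $d\ge3$ we know of no earlier lower bound that stays positive as $p\to\infty$, or that exceeds $1/(p-1)$ for large $p$. The latter threshold is the obstacle to the \emph{$C^{p'}$ conjecture}. This asserts that, for $p>2$, functions with bounded $p$-Laplacian are locally $C^{1,1/(p-1)}$, like $|x|^{p/(p-1)}$. It was proved in the plane by Ara\'ujo, Teixeira and Urbano \cite{ATU}, and the range near $p=2$ is treated in \cite{LL}.

For $p=\infty$, Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ limits the exponent to $1/3$ \cite{Ar}. After the work of Savin \cite{Sa} and of Evans and Savin \cite{ESa}, Xu \cite{Xu} reached this exponent in the plane. In higher dimensions Evans and Smart \cite{ESm} proved differentiability everywhere, and a recent preprint of OpenAI \cite{OAI} proves $C^{1,\alpha}$ regularity with an unspecified $\alpha>0$. That result gives no estimate for finite $p$.

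In Section \ref{sec:flat} we prove a Liouville theorem for a limiting equation with noise, and in Section \ref{sec:unif} we deduce an estimate uniform in $p$. Section \ref{sec:inf} treats entire infinity harmonic functions. Section \ref{sec:opt} identifies the exponent, and Section \ref{sec:disc} discusses what remains open.

\subsection{Setting and notation}
Throughout, $d\ge2$ and $B_r=B(0,r)$. For a symmetric matrix $A$ we write $A[\xi]=\xi\cdot A\xi$. We write $\Delta_pu=\operatorname{div}(|Du|^{p-2}Du)$. Equation \eqref{eq:main} is understood in the viscosity sense after multiplication by $|Du|^2$, and $\epsilon=0$ corresponds to $p=\infty$.

We use the following standard facts.
\begin{itemize}
\item[(A)] For fixed $p\in(2,\infty)$ there is $\sigma>0$ such that weak solutions of $-\Delta_pu=f$ satisfy $\|u\|_{C^{1,\sigma}(B_{1/2})}\le C(\|u\|_\infty+\|f\|_\infty^{1/(p-1)})$ \cite{DB,To}. Where $|Du|$ stays between positive constants the equation is uniformly elliptic. There interior $W^{2,q}$ estimates hold for all $q<\infty$, and $u$ is smooth if $f=0$.
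\item[(B)] $p$-harmonic functions are viscosity solutions of \eqref{eq:main} with $f=0$ \cite{JLM}.
\item[(C)] If $u$ is infinity harmonic near a closed ball, the $p$-harmonic functions in the ball with boundary values $u$ converge uniformly to $u$ as $p\to\infty$ \cite{BDM,Je}.
\end{itemize}
We also use the theorem on sums \cite[Theorem 3.2]{CIL} and one theorem from \cite{OAI}, stated below as Theorem \ref{thm:OAI}.

\subsection{Statements of results}
Our main result determines the optimal exponent in the limit of small noise.

\begin{theorem}\label{thm:sharp}
For every $d\ge2$ and $0<\alpha<1/3$ there is $p_0$ such that, for $p_0\le p<\infty$, every bounded $p$-harmonic function in $B_1\subset\R^d$ satisfies
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C(d,p,\alpha)\|u\|_{L^\infty(B_1)}.
\]
Consequently $\lim_{p\to\infty}\alpha^*(d,p)=1/3$ in every dimension.
\end{theorem}

The last assertion follows from the first and \eqref{eq:IM}, since planar examples extend trivially to $\R^d$. The next theorem is the $C^{p'}$ conjecture for large $p$.

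\begin{theorem}\label{thm:cpp}
For every $d\ge2$ there is $p_1$ such that, for $p_1\le p<\infty$ and $f\in L^\infty(B_1)$, every bounded weak solution of $-\Delta_pu=f$ in $B_1$ satisfies
\[
\|u\|_{C^{1,1/(p-1)}(B_{1/2})}\le C(d,p)\big(\|u\|_\infty+\|f\|_\infty^{1/(p-1)}\big).
\]
\end{theorem}

Both theorems depend on an estimate whose constants do not involve the noise.

\begin{theorem}\label{thm:unif}
There are $\epsilon_0,\alpha_0,C>0$, depending only on $d$, with the following property. If $0\le\epsilon\le\epsilon_0$ and $f$ is bounded and continuous, every bounded, locally Lipschitz solution of \eqref{eq:main} in $B_1$ satisfies
\[
\|Du\|_{C^{0,\alpha_0}(B_{1/2})}\le C\big(\osc_{B_1}u+\|f\|_\infty\big).
\]
\end{theorem}

In particular, the convergence in (C) holds in $C^1_{\rm loc}$. Theorem \ref{thm:unif} also applies in the interior to the solutions constructed in \cite{APSS}.

\section{The flat case}\label{sec:flat}

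For $0\le\kappa\le1$, $\mu\ge0$ and $z=(y,t)\in\R^d\times\R$, consider
\begin{equation}\label{eq:flat}
D^2v[(\kappa D_yv,1)]+\mu\Delta_yv=0.
\end{equation}
Subsolutions satisfy $\ge0$ at upper test functions. With $\kappa=1$ and $\mu=0$ this equation comes from \cite{ESa}. The following notion is taken from \cite{OAI}.

\begin{definition}
Fix $C_0\ge1$. A pair $(\xi,b)\in\R^d\times\R$ is a \emph{fit} of $v$ at $z$ of radius $R$ if
\begin{equation}\label{eq:fit}
\big|v\big(z+(\kappa\ell\xi+k,\ell)\big)-v(z)-\xi\cdot k-b\ell\big|\le C_0R\qquad\text{for }|k|,|\ell|\le R.
\end{equation}
We call $v$ \emph{fitted} if it has a fit of every radius at every point, and \emph{normalized} if $v(0)=0$ and $(0,0)$ is a fit of radius $1$ at the origin.
\end{definition}

\begin{theorem}[{\cite[Section 3, Liouville Theorem]{OAI}}]\label{thm:OAI}
If $\kappa=1$ and $\mu=0$, every fitted continuous viscosity solution of \eqref{eq:flat} on $\R^d\times\R$ is affine.
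\end{theorem}

Our goal in this section is the same statement for $\mu>0$.

\begin{lemma}\label{lem:comp}
Let $v_i$ be continuous and normalized, with parameters $\kappa_i\to\kappa$.
\begin{itemize}
\item[(i)] Suppose that for each $R$, $v_i$ has a fit of radius $R$ at the origin for large $i$. Then on each compact set $|v_i(z)|\le C(1+|z|^{3/2})$ for large $i$, where $C=C(C_0)$.
\item[(ii)] Suppose that for each $R$ and each compact set, $v_i$ has fits of radius $R$ at all points of the set for large $i$. Then a subsequence converges locally uniformly to a fitted function.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\xi,b)$ and $(\xi',b')$ be fits at one point, of radii $R$ and $R/2$. Taking $\ell=0$ gives $|\xi-\xi'|\le3C_0$. The point given by $k=0$, $\ell=R/(6C_0)$ in the first fit is then covered by the second, so $|b-b'|\le C(1+|\xi'|)$.

Hence, if the fit of radius $1$ at $z$ is bounded, a fit of dyadic radius $R$ satisfies $|\xi|\le CJ$ and $|b|\le CJ^2$, where $J=1+|\log R|$. It follows that $|v_i-v_i(z)|\le CRJ^2$ on $B(z,R/(CJ))$. Taking $z=0$ and $R$ large proves (i). By (i) and \eqref{eq:fit}, fits of a fixed radius are bounded on compact sets. Taking $R$ small now gives equicontinuity, and the fits pass to the limit.
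\end{proof}

Let $\kappa=1$. The theorem on sums has the following direct consequence. Suppose that $\sum c_iw_i(z_i)-\Psi(z_1,\dots,z_m)$ has a local maximum, where $\Psi$ is $C^2$ and $w_i$ is a subsolution if $c_i>0$ and a supersolution if $c_i<0$. Then at that point
\begin{equation}\label{eq:sums}
D^2\Psi[\sigma_0]+\mu\sum_{j=1}^dD^2\Psi[\sigma_j]\ge0.
\end{equation}
Here $\sigma_0$ moves $z_i$ with velocity $(\xi_i,1)$, where $\xi_i=c_i^{-1}D_{y_i}\Psi$, and $\sigma_j$ moves every $z_i$ with velocity $(e_j,0)$.

The next lemma is a strong comparison principle in the spirit of \cite{Tr}.

\begin{lemma}\label{lem:strong}
Let $\kappa=1$ and $\mu>0$. Let $W\le v$ be a continuous subsolution and a continuous supersolution in a connected open set. Assume that $W$ is locally Lipschitz in $y$, locally uniformly in $t$. If $W=v$ at one point, then $W\equiv v$.
\end{lemma}

\begin{proof}
Otherwise there is a ball $B(z_0,r)$, with closure in the domain, in which $W<v$ and which has a boundary point $z_1$ where $W=v$. Let $L$ be a Lipschitz constant of $W$ in $y$ near the closed ball. Choose $\vartheta>0$ so that
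\[
A(\xi)=(\xi,1)\otimes(\xi,1)+\mu\operatorname{diag}(I,0)
\]
has eigenvalues in $[3\vartheta,1/\vartheta]$ for $|\xi|\le L+1$.

For $0<2a<a_1$ put $\rho(z)=|z-z_0|-r+2a$ and $g=-\log\rho$, and consider the shell $\{a\le\rho\le a_1\}$. Fix $a_1$ so small that $\tr(A(\xi)D^2g)\ge2\vartheta|Dg|^2$ on the shell. Then fix $a$ so that $\log(a_1/2a)>L^2/(2\vartheta)$. For $z$ in the shell and $z'$ in a small neighborhood of it, let
\[
\Phi(z,z')=W(z')-v(z)+\delta g(z)-\frac{\vartheta}{2\delta}|y-y'|^2-N(t-t')^2.
\]
If $t=t'$, then $\Phi\le W(z)-v(z)+\delta g(z)+\delta L^2/(2\vartheta)$. This is less than $\Phi(z_1,z_1)$ on the outer sphere by the choice of $a$, and on the inner sphere when $\delta$ is small. So for small $\delta$, and then large $N$, $\Phi$ has an interior maximum.

At the maximum, the $y$-gradient $\xi'$ of the test function for $W$ satisfies $|\xi'|\le L$, and that for $v$ is $\xi=\xi'+\delta D_yg$. For small $\delta$ we have $|\xi|\le L+1$, and \eqref{eq:sums} gives
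\[
0\le\frac\vartheta\delta|\xi-\xi'|^2-\delta\tr(A(\xi)D^2g)\le-\vartheta\delta|Dg|^2<0,
\]
which is absurd.
\end{proof}

\begin{proposition}\label{prop:visc}
If $\mu>0$, every fitted continuous viscosity solution of \eqref{eq:flat} on $\R^d\times\R$ is affine.
\end{proposition}

\begin{proof}
If $\kappa=0$, then $v$ is harmonic after a linear change of variables, and it has subquadratic growth by Lemma \ref{lem:comp}. If $\kappa>0$, replacing $v$ by $\kappa v$ reduces to $\kappa=1$.

Let $\mathcal V$ be the class of fitted solutions with the given $\mu$ and $C_0$. It is invariant under translations, under addition of affine functions of $t$, and under
\[
v\mapsto R^{-1}v(Ry,Rt),\qquad v\mapsto v(y+t\xi,t)-\xi\cdot y,\qquad v\mapsto-v(y,-t).
\]
Following \cite{OAI}, for $\sigma>0$ we consider the envelope
\[
E_\sigma v(y,t)=\sup\Big\{\sum\lambda_iv(y_i,t)-\frac1{2\sigma}\sum\lambda_i|y_i-y|^2\Big\},
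\]
where the supremum is over finite convex combinations with $\sum\lambda_iy_i=y$. Thus $E_\sigma v-|y|^2/(2\sigma)$ is the concave envelope in $y$ of $v-|y|^2/(2\sigma)$. By the growth bound in Lemma \ref{lem:comp}, the supremum is attained and nearly optimal combinations have bounded variance. Hence $E_\sigma v(y,t)$ is locally Lipschitz in $y$, and continuous in $(\sigma,y,t)$ and in the normalized function $v$.

Let $c$ be the supremum of $(E_\sigma v-v)(z)/\sigma$ over $v\in\mathcal V$, $\sigma>0$ and all $z$. By the invariances it suffices to consider $\sigma=1$, $z=0$ and normalized $v$. So $c$ is finite and attained, by Lemma \ref{lem:comp}.

\emph{Step 1: $c=0$.} After a translation in time, there is $v\in\mathcal V$ such that $W(y,t)=E_tv(y,t)-ct$ satisfies $W\le v$ for $t>0$, with equality at $(0,1)$.

We claim that $W$ is a subsolution. Let $\varphi$ touch $E_tv(y,t)$ from above at $(y_0,t_0)$. Take an optimal combination there, with weights $\lambda_i>0$ and points $z_i^0=(y_i^0,t_0)$. Write bars for $\lambda$-averages and put
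\[
\Psi=\varphi(\bar y,\bar t)+\frac1{2\bar t}\sum\lambda_i|y_i-\bar y|^2+N\sum\lambda_i(t_i-\bar t)^2+\sum|z_i-z_i^0|^4.
\]
As $N\to\infty$, the function $\sum\lambda_iv(z_i)-\Psi$ has local maxima tending to $(z_i^0)$. The term containing $N$ does not contribute to \eqref{eq:sums}, and $\xi_i\to D_y\varphi+(y_i^0-y_0)/t_0$.

Along the limiting direction $\sigma_0$, the point $\bar y$ has velocity $D_y\varphi$, while $\bar t$ and all the $y_i-\bar y$ are multiplied by one affine factor. So the variance term is affine along $\sigma_0$. It is constant along each $\sigma_j$. Thus \eqref{eq:sums} yields $D^2\varphi[(D_y\varphi,1)]+\mu\Delta_y\varphi\ge0$, proving the claim.

Lemma \ref{lem:strong} now gives $W\equiv v$ for $t>0$. At a maximum point of $v(y,1)-|y|^2/2$ we have $E_1v=v$, so $c=0$.

\emph{Step 2: conclusion.} Letting $\sigma\to\infty$, we see that every $v\in\mathcal V$ is concave in $y$. By time reversal it is also convex, so $v=a(t)+\xi(t)\cdot y$. The fit of radius $|t|$ at the origin gives $|\xi(t)-\xi(0)|\le2C_0$.

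Suppose that $\xi\cdot e-\phi$ has a strict local maximum at $t_0$, where $e\in\R^d$ and $\phi''(t_0)<0$. Then $v-N\phi(t)-|y-Ne|^2$ has a local maximum at a time $t_N\to t_0$, and there $N\phi''+2|\xi|^2+2\mu d\ge0$. This is false for large $N$. So $\xi\cdot e$ is convex and bounded, hence constant. The equation then gives $a''=0$.
\end{proof}

\section{The uniform estimate}\label{sec:unif}

Until the proof of Theorem \ref{thm:unif}, $0\le\epsilon\le1/64$ and $u$ is $1$-Lipschitz on $\R^d$. We measure flatness on cylinders whose width accounts for both the error and the noise.

\begin{definition}
Let $0<\theta\le1$ and $\tau>0$. A vector $P$ is a \emph{$\theta$-slope} at $(x,\tau)$ if, with $\omega=\theta+\sqrt\epsilon\,|P|$ and some $a\in\R$,
\[
|u(x+\ell P+k)-u(x)-a\ell-P\cdot k|\le\theta\omega\tau\qquad\text{for }|\ell|\le\tau,\ |k|\le\omega\tau.
\]
\end{definition}

Every slope satisfies $|P|\le2$, and $0$ is always a $1$-slope.

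\begin{lemma}\label{lem:slopes}
Let $P$ be a $\theta$-slope at $(x,\tau)$ and $P'$ a $\theta'$-slope at $(x,\tau')$, where $\theta/\theta'$ and $\tau/\tau'$ lie in $[1/2,2]$. Then $|P-P'|\le10\max(\theta,\theta')$.
\end{lemma}

\begin{proof}
By symmetry assume $\omega'\tau'\le\omega\tau$. Taking $\ell=0$ gives $|P-P'|\le\theta'+2\theta\omega/\omega'$. Since $\omega\le2\omega'+\sqrt\epsilon|P-P'|$ and $\theta\le2\omega'$, the right side is at most $\theta'+4\theta+4\sqrt\epsilon|P-P'|$.
\end{proof}

\begin{lemma}\label{lem:improve}
There are $M\ge4$ and $\epsilon_0>0$, depending only on $d$, with the following property. Let $\epsilon\le\epsilon_0$, $\theta\le1/2$ and $\tau\le\theta^2/M$. Suppose that $|\Delta_\infty u+\epsilon|Du|^2\Delta u|\le1$ in $B(x,M\tau)$ in the viscosity sense. Suppose also that $u$ has a $2\theta$-slope at $(x',\tau')$ whenever $|x'-x|<M\tau$ and $\tau'\le M\tau$. Then $u$ has a $\theta$-slope at $(x,\tau)$.
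\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $M=i$ and $\epsilon\le1/i$. We mostly suppress the index $i$. Let $P$ be a $2\theta$-slope at $(x,\tau)$, with coefficient $a$. Put $\omega=\theta+\sqrt\epsilon|P|$, $\kappa=\theta/\omega$, $T(y,t)=x+\tau(tP+\omega y)$ and
\[
v_i(y,t)=\frac{u(T(y,t))-u(x)-\tau(at+\omega P\cdot y)}{\theta\omega\tau}.
\]
Then $v_i$ is normalized, with $C_0=10$. We may assume that $\kappa\to\kappa_\infty$.

For $x'=T(z)$ and $P'=P+\theta\xi$, substitution gives
\begin{multline}\label{eq:convert}
u(x'+\tau\ell P'+\tau\omega k)-u(x')-a'\tau\ell-\tau\omega P'\cdot k\\
=\theta\omega\tau\big[v_i\big(z+(\kappa\ell\xi+k,\ell)\big)-v_i(z)-\xi\cdot k-b\ell\big],
\end{multline}
where each of $a'$ and $b$ determines the other. Let $P'$ be a $2\theta$-slope at $(x',2R\tau)$, and put $\varrho=(2\theta+\sqrt\epsilon|P'|)/\omega$. The bracket is at most $4\varrho R$ in absolute value for $|\ell|\le2R$ and $|k|\le2\varrho R$. Moreover
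\begin{equation}\label{eq:width}
\varrho\ge2\kappa,\qquad|\varrho-1-\kappa|\le\sqrt\epsilon\,\kappa|\xi|.
\end{equation}
If $\xi$ stays bounded, then $1/2\le\varrho\le5/2$ for large $i$, and $(\xi,b)$ is a fit of radius $R$.

At $z=0$, Lemma \ref{lem:slopes} bounds $\xi$ for each fixed $R$. So the $v_i$ are locally bounded, by Lemma \ref{lem:comp}(i). Now let $z$ lie in a compact set and $R=1$. Taking $\ell=0$ gives $|\xi|\min(2\varrho,1)\le C+4\varrho$, hence $\kappa|\xi|\le C+4\varrho$. By \eqref{eq:width}, $1/2\le\varrho\le5/2$ for large $i$, and so $\xi$ is bounded. Lemma \ref{lem:slopes} extends this to each fixed $R$. By Lemma \ref{lem:comp}(ii), a subsequence of $v_i$ converges to a fitted function $v$.

On any fixed ball, for large $i$, the chain rule gives
\[
\Big|D^2v_i[(\kappa D_yv_i,1)]+\frac{\epsilon|P+\theta D_yv_i|^2}{\omega^2}\Delta_yv_i\Big|\le\frac{\tau}{\theta\omega}\le\frac1i.
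\]
This holds in the viscosity sense although $T$ is not injective. Indeed, perturb an upper test function for $u\circ T$ so that its Hessian $H$ is positive on the kernel of $DT$. Restricting it to the hyperplane $H$-orthogonal to that kernel gives a test function $\psi$ for $u$ with $H\ge D^2(\psi\circ T)$. Lower test functions are treated in the same way.

Since $\sqrt\epsilon|P|/\omega=1-\kappa$ and $\sqrt\epsilon\,\theta/\omega\to0$, the limit $v$ solves \eqref{eq:flat} with parameters $\kappa_\infty$ and $\mu=(1-\kappa_\infty)^2$. Theorem \ref{thm:OAI} or Proposition \ref{prop:visc} shows that $v=\xi\cdot y+qt$. For this $\xi$, with $z=0$ and $b=q+\kappa|\xi|^2$, the bracket in \eqref{eq:convert} tends to zero on bounded sets. Also $(\theta+\sqrt\epsilon|P+\theta\xi|)/\omega\to1$. So $P+\theta\xi$ is a $\theta$-slope at $(x,\tau)$ for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unif}]
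First let $u$ be $1$-Lipschitz and $|f|\le1$, and extend $u$ to a $1$-Lipschitz function on $\R^d$. Put $\theta_j=2^{-j}$ and $\tau_j=M^{-j-1}$. By induction and Lemma \ref{lem:improve}, $u$ has $\theta_j$-slopes at $(x,\tau)$ whenever $\tau\le\tau_j$ and $|x|<1-\sum_{i<j}\tau_i$. This includes all $x\in B_{2/3}$.

Fix such an $x$, and let $P_j$ be a $\theta_j$-slope at $(x,\tau_j)$, with width $\omega_j$. Lemma \ref{lem:slopes}, applied along intermediate dyadic scales, gives $|P_j-P_{j+1}|\le C\theta_j$. Hence $P_j$ converges to some $P$, with $|P_j-P|\le C\theta_j$, and $\omega_j\le C\omega_{j+1}$.

Given $0<|k|\le\tau_0$, take the largest $j$ with $|k|\le\omega_j\tau_j$. Then $\omega_j\tau_j\le C|k|$ and $\theta_{j+1}\tau_{j+1}<|k|$. Therefore
\[
|u(x+k)-u(x)-P\cdot k|\le C\theta_j|k|\le C|k|^{1+\alpha_0},\qquad\alpha_0=\frac{\log2}{\log2M}.
\]
This bounds the $C^{0,\alpha_0}$ norm of $Du$ on $B_{1/2}$.

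In general we may shrink the ball slightly and assume that $N=\sup(1-|x|)|Du(x)|$ is finite. With $r=(1-|x|)/2$, scaling gives
\[
r^{1+\alpha_0}[Du]_{C^{0,\alpha_0}(B(x,r/2))}\le C(N+\|f\|_\infty).
\]
So $r|Du(x)|\le\delta^{-1}\osc u+C\delta^{\alpha_0}(N+\|f\|_\infty)$ for $0<\delta<1/2$. Choosing $\delta$ small bounds $N$ and completes the proof.
\end{proof}

\section{The noiseless case}\label{sec:inf}

To pass from $\alpha_0$ to $1/3$ we need the following proposition.

\begin{proposition}\label{prop:liouville}
An infinity harmonic function on $\R^d$ with $|u|\le C(1+|x|)^{\beta_0}$, where $\beta_0<4/3$, is affine.
\end{proposition}

The proof compares $|Du|$ with the gradient of Aronsson's homogeneous planar solutions \cite{Ar}, by a maximum principle of the type used by Modica \cite{Mo}. We start with a pointwise inequality. The linearized identities behind it have close analogues in \cite{ESm}.

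\begin{lemma}\label{lem:touch}
Let $u$ be infinity harmonic near $x_0$, with $s=|Du(x_0)|>0$ and $e=Du(x_0)/s$. Suppose that $\psi(x,u,|Du|)$ has a local maximum at $x_0$, where $\psi(x,t,s)$ is $C^2$ and $\psi_s>0$. Let $\partial=e\cdot D_x+s\partial_t$, with constant coefficients. Then at this point
\[
\partial\psi=0,\qquad s\psi_s\,\partial^2\psi\le|\psi_x|^2-s^2\psi_t^2.
\]
\end{lemma}

\begin{proof}
Subtracting $|x-x_0|^4$, we may assume that the maximum is strict. Let $v$ be the $p$-harmonic approximation from (C). By Theorem \ref{thm:unif}, $v\to u$ in $C^1$ near $x_0$. So $v$ is smooth there, and $\psi(x,v,|Dv|)$ has local maxima $x_p\to x_0$.

Put $q=Dv$, $h=|q|^2/2$ and $a=Dh$, and let $a^\perp$ be the component of $a$ orthogonal to $q$. The equation reads $a\cdot q=-\epsilon|q|^2\Delta v$. Differentiating it shows that
\[
\mathcal L\phi=D^2\phi[q]+\epsilon|q|^2\Delta\phi+2a^\perp\cdot D\phi
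\]
annihilates each $v_{x_k}$. Hence $\mathcal Lh=|a|^2+\epsilon|q|^2|D^2v|^2$. Also $\mathcal Lv=0$ and $\mathcal Lx=2a^\perp$.

Regard $\psi$ as a function of $(x,t,h)$, and put $b=\psi_x+\psi_tq$. At $x_p$ we have $\psi_ha=-b$, so $a$ is bounded, and
\[
0\ge2a^\perp\cdot\psi_x+\psi_h\big(|a|^2+\epsilon|q|^2|D^2v|^2\big)+D^2\psi[(q,|q|^2,a\cdot q)]+O(\epsilon).
\]
Thus $\epsilon|D^2v|^2$ is bounded, and $a\cdot q=O(\sqrt\epsilon)$. In the limit $b\cdot q=0$, and
\[
\psi_hD^2\psi[(q,|q|^2,0)]\le|b|^2=|\psi_x|^2-s^2\psi_t^2.\qedhere
\]
\end{proof}

Fix $1<\beta<4/3$, and let $\cC$ be the class of infinity harmonic functions on $\R^d$ with $|u|\le|x|^\beta$. It is invariant under $u\mapsto-u$ and under the \emph{rescalings} $u\mapsto\lambda^{-\beta}u(\lambda x)$. By Theorem \ref{thm:unif} it is compact in $C^1_{\rm loc}$, and its elements satisfy $|Du|\le C|x|^{\beta-1}$.

For $s>0$ and $t\in\R$ define
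\[
R=\Big(\frac s\beta\Big)^{1/(\beta-1)},\qquad z=\frac ts,\qquad w=\frac{R^2}{\beta^2}-z^2,\qquad\psi_0=R^2-\beta w-|x|^2.
\]
When $u$ is given, these are evaluated at $t=u(x)$, $s=|Du(x)|$. Note that $w\ge0$ means $|t|\le R^\beta$.

Write $\cD=s\partial_s$, at fixed $(x,t)$, and $\partial_z=s\partial_t$. Then
\[
\cD R=\frac R{\beta-1},\qquad\cD w=\frac{2R^2}{\beta(\beta-1)}-2w>0,\qquad\cD\psi_0=2\beta w.
\]
So for $|t|\le|x|^\beta$, $x\ne0$, there is a unique $s=F(|x|,t)$ with $w\ge0$ and $\psi_0=0$. The function $F$ is continuous, and $F(r,t)\ge\beta r^{\beta-1}$.

We also have $\partial^2\psi_0=2(\beta-1)$ and $|D_x\psi_0|^2-(\partial_z\psi_0)^2=4\beta(\beta-1)w-4\psi_0$. Suppose that $\psi_0+g$ has a nonnegative local maximum at which $\cD(\psi_0+g)>0$. Expanding the inequality of Lemma \ref{lem:touch} and using $\psi_0\ge-g$, we obtain
\begin{equation}\label{eq:key}
\cN g-4g+\cD g\,\partial^2g-|g_x|^2\le0,
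\end{equation}
where
\[
\cN=2\beta w\,\partial^2+2(\beta-1)\cD+4x\cdot D_x+4\beta z\,\partial_z.
\]
Direct calculation gives $\partial w=-2z$, $\cN\log R=2$, $\cN w=4w-4R^2/\beta$, and hence
\begin{equation}\label{eq:powers}
\cN w^2=\frac{8R^2}\beta w+O(w^2),\qquad\cN w^{3/2}=O(w^{3/2}).
\end{equation}

\begin{lemma}\label{lem:modica}
Every $u\in\cC$ satisfies $|Du|\le F(|x|,u)$ for $x\ne0$. Equivalently, $\psi_0\le0$ wherever $w\ge0$.
\end{lemma}

\begin{proof}
Let $K\ge1$ be the least number such that the inequality holds for all $v\in K^{-1}\cC$, and suppose that $K>1$. By compactness and scaling, equality holds for some such $v$ at some point. Since $|v|\le|x|^\beta/K$, there is $c>0$ such that $\psi_0\le-cR^2$ whenever $0\le w\le cR^2$.

Let $\nu$ be the supremum of $\psi_0/R^2+\delta\cosh(mz/R)$ over $v\in K^{-1}\cC$ and points with $s>0$, $w\ge0$. Then $\delta\le\nu\le\delta\cosh m$. By compactness the supremum is attained with $R=1$, and for small $\delta$ we have $w>c$ there.

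Apply \eqref{eq:key} to $g=\delta R^2\cosh(mz/R)-\nu R^2$. Since $\cN R^2=4R^2$, its left side is at least
\[
\delta(2\beta cm^2-Cm)\cosh(mz)-C_m\delta^2.
\]
This is positive if we choose $m$ large and then $\delta$ small, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ray}
If $u\in\cC$, $|x_0|=1$ and $u(x_0)=1$, then $u(rx_0)=r^\beta$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Suppose that $u(r_1x_0)<r_1^\beta$ for some $r_1>1$. At $x_0$ we have $Du=\beta x_0$, $R=1$ and $w=0$.

\emph{Step 1: for some $\delta>0$,}
\begin{equation}\label{eq:strict}
\psi_0+2\delta w^2\le0\quad\text{at points near $x_0$ with }w\ge0.
\end{equation}
Put $\chi=|x/|x|-x_0|^2$. Fix $0<c<1$ so small that $u<r_1^\beta$ on the cap $\{|x|=r_1,\ \chi\le c\log2r_1\}$. We choose $\Lambda$ large, then $m$ large, then $\delta$ small, and set
\[
\zeta=c\log2R-\chi-\Lambda w^2,\qquad g=\delta R^mw^2\zeta_+^3.
\]
Constants $C,c_1$ below are independent of $\Lambda,m,\delta$. Constants $C',c'$ may depend on $\Lambda$ and $m$.

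We claim that $\psi_0+g\le0$ on the set where $u>0$, $w\ge0$ and $1/2\le R\le r_1$. Otherwise it has a positive maximum. There $0\le-\psi_0<g$, so $w>0$ and $\zeta>0$. In particular $R>1/2$ and $w\le C\Lambda^{-1/2}$. Also $|x|=R+O(w)$ and $u=R^\beta+O(w)$, so the choice of $c$ excludes $R=r_1$ when $\Lambda$ is large. Hence the maximum is interior. Since $\cD(\psi_0+g)\ge(2\beta-C'\delta)w>0$, inequality \eqref{eq:key} applies.

The identity $\partial(\psi_0+g)=0$ gives $x\cdot e=\beta z+O(C'\delta w)$. As $|x|^2-\beta^2z^2=\beta(\beta-1)w-\psi_0$, the component of $e$ orthogonal to $x$ is at most $C\sqrt w$. Therefore $|\partial\chi|\le C\sqrt w$, $|\cN\chi|\le Cw$ and $\partial\zeta=4\Lambda wz+O(\sqrt w)$. The product rule and \eqref{eq:powers} yield
\[
\frac{\cN g}g\ge2m-C+\frac{8R^2}{\beta w}+\frac{6c-C\sqrt w-C\Lambda w}\zeta+\frac{12\beta w(\partial\zeta)^2}{\zeta^2}.
\]
For large $\Lambda$ we have $C\sqrt w\le c$. If also $C\Lambda w\le c$, the term with denominator $\zeta$ is at least $4c/\zeta$. If instead $C\Lambda w>c$, then $\partial\zeta\ge c_1\Lambda w$ for large $\Lambda$, and
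\[
-\frac{C\Lambda w}\zeta+\frac{12\beta w(\partial\zeta)^2}{\zeta^2}\ge-\frac Cw\ge-\frac{C\Lambda}c.
\]
In both cases, for $m$ large, $\cN g-4g\ge c'g(1/w+1/\zeta)$.

On the other hand, $|\cD g|+|g_x|\le C'g(1/w+1/\zeta)$ and $|\partial^2g|+|g_x|\le C'\delta$. This contradicts \eqref{eq:key} for small $\delta$, and proves the claim. Since $\zeta>0$ at $x_0$, \eqref{eq:strict} follows after decreasing $\delta$.

\emph{Step 2: \eqref{eq:strict} is impossible.} Constants may now depend on $\delta$. For small $\eta>0$ put $\lambda=1+\eta^4$ and
\[
\Gamma(t,s)=R^2-\beta w+\delta w^2+\eta w^{3/2},\qquad\Psi(x)=\Gamma(u,\lambda|Du|)-|x|^2-|x-x_0|^4.
\]
Consider $\Psi$ on a fixed small closed ball around $x_0$, at the points where $w(u,\lambda|Du|)\ge0$. Since $\cD\Gamma>0$ for $w>0$, we have $\Psi(x_0)>0$. Where $w(u,\lambda|Du|)=0$ we have $\Gamma=u^{2/\beta}\le|x|^2$, so $\Psi\le0$.

The function $\Gamma$ is Lipschitz in $s$. Using \eqref{eq:strict} if $w(u,|Du|)\ge0$, and $u\le|x|^\beta$ otherwise, we get
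\[
\Psi\le\max_{w\ge0}(\eta w^{3/2}-\delta w^2)+C\eta^4-|x-x_0|^4\le C\eta^4-|x-x_0|^4.
\]
So $\Psi$ has a positive interior maximum at which $w>0$ and $|x-x_0|\le C\eta$. There $w\to0$ as $\eta\to0$.

Apply Lemma \ref{lem:touch}, evaluating all quantities at $(u,\lambda|Du|)$. The only effect of $\lambda$ is to multiply $\Gamma_{zz}$ and $\Gamma_z^2$ by $\lambda^{-2}$. Since $\cD\Gamma\cdot\Gamma_{zz}$ and $\Gamma_z$ are bounded, \eqref{eq:key} holds up to an error $O(\eta^4)$, with
\[
g=\delta w^2+\eta w^{3/2}-|x-x_0|^4.
\]
By \eqref{eq:powers}, $\cN g-4g\ge-C\eta^3$ for small $\eta$. Moreover $\cD g\ge c_1\eta w^{1/2}$, $\partial^2g\ge c_1\eta w^{-1/2}$ and $|g_x|\le C\eta^3$. Hence $c_1^2\eta^2\le C\eta^3$, which is false for small $\eta$.
\end{proof}

We next describe the planar solutions. Put $\Pi(t)=(F(1,t)^2-\beta^2t^2)^{1/2}$ and $k=\sqrt{\beta/(\beta-1)}$. On $\{|x|=1,\ \psi_0=0,\ w\ge0\}$ write $\beta z=R\cos\phi$, with $0\le\phi\le\pi$. Then
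\[
R^{-2}=1-\frac{\sin^2\phi}\beta,\quad t=R^\beta\cos\phi,\quad\Pi=\frac{\beta R^\beta\sin\phi}k,\quad-\frac{dt}{\Pi}=\frac{\sin^2\phi\,d\phi}{k(\beta-\sin^2\phi)}.
\]
So $G'=-\Pi(G)$ has a strictly decreasing solution $G\colon[0,L]\to[-1,1]$ with $G(0)=1$ and $G(L)=-1$, where
\[
L=\pi(1-1/k),\qquad1-G(\theta)=O(\theta^{4/3}).
\]
The assumption $\beta<4/3$ says exactly that $L>\pi/2$.

If $\theta$ is the angle from a fixed direction, then $\Delta_\infty(|x|^\beta\gamma(\theta))=|x|^{3\beta-4}\mathcal E[\gamma]$, where
\[
\mathcal E[\gamma]=\gamma'^2\gamma''+\beta(2\beta-1)\gamma\gamma'^2+\beta^3(\beta-1)\gamma^3.
\]
Differentiating $\psi_0=0$ shows that $\mathcal E[G]=0$ on $(0,L)$.

Call a unit vector $\omega$ a \emph{positive ray} of $u$ if $u(r\omega)=r^\beta$ for all $r>0$, and a \emph{negative ray} if $u(r\omega)=-r^\beta$ for all $r>0$. Limits of rescalings of $u$ keep the rays of $u$. Below, $\dist$ is the distance on the sphere.

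\begin{lemma}\label{lem:add}
Let $u\in\cC$ have a positive ray $\omega_0$.
\begin{itemize}
\item[(i)] Every negative ray of $u$ is at distance at least $L$ from $\omega_0$.
\item[(ii)] For every unit vector $\xi\perp\omega_0$, some element of $\cC$ has all the rays of $u$ and a negative ray $\omega_1$ with $\dist(\omega_0,\omega_1)=L$ and $\omega_1\cdot\xi\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The infimum $U$ of all rescalings of $u$ is a locally Lipschitz viscosity supersolution, of the form $U=|x|^\beta g(x/|x|)$. At each point it is attained by a limit of rescalings. So Lemma \ref{lem:modica} gives $|\nabla g|\le\Pi(g)$ almost everywhere. Thus $G^{-1}(g)$ is $1$-Lipschitz on the sphere, which proves (i).

We claim that if $K=g(\omega')>0$ and $0<\theta_1<L$, then
\begin{equation}\label{eq:descent}
\min\{g(\omega):\dist(\omega,\omega')\le\theta_1\}\le KG(\theta_1).
\end{equation}
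Let $\gamma$ solve $\mathcal E[\gamma]+\delta\gamma''=\sqrt\delta$, with $\gamma(0)=K$ and $\gamma'(0)=0$. Write this as a first order system for $\gamma$ and $\gamma'^3/3+\delta\gamma'$. As $\delta\to0$, every limit solves $\mathcal E=0$ and has $\gamma'<0$ for small $\theta>0$. All solutions with $\gamma'<0$ are positive multiples of translates of $G$, so $\gamma\to KG$ in $C^1[0,\theta_1]$.

For small $\delta$, we have $\gamma''<0$ on a fixed interval at $0$, and $\gamma''$ is uniformly bounded on the rest of $[0,\theta_1]$. Therefore $\gamma$ is strictly decreasing, and $\mathcal E[\gamma]>0$ on $[0,\theta_1]$.

If \eqref{eq:descent} fails, we can choose $\delta$ so that $g>\gamma(\theta_1)$ on the closed cap. The function $\gamma^{-1}(\min(g,K))-\dist(\cdot,\omega')$ vanishes at $\omega'$ and is negative on the boundary of the cap. Let $\theta_0\ge0$ be its maximum. Then $|x|^\beta\gamma(\dist(\cdot,\omega')+\theta_0)$ touches $U$ from below, at $\omega'$ if $\theta_0=0$ and at another interior point if $\theta_0>0$. In both cases it is $C^2$ at the contact point, with positive infinity Laplacian. This contradiction proves \eqref{eq:descent}.

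Apply \eqref{eq:descent} with $\omega'=\omega_0\cos\eta+\xi\sin\eta$, where $K\ge G(\eta)\ge1-C\eta^{4/3}$. We get $\omega$ with $\omega\cdot\omega'\ge\cos\theta_1$ and $g(\omega)\le G(\theta_1)+C\eta^{4/3}$. The Lipschitz bound gives $\omega\cdot\omega_0\le\cos\theta_1+C\eta^{4/3}$, with $C$ depending on $\theta_1$. Hence $\omega\cdot\xi\ge-C\eta^{1/3}$.

Let $\eta\to0$ and then $\theta_1\to L$. We obtain $\omega_1$ with $g(\omega_1)=-1$, $\dist(\omega_0,\omega_1)=L$ and $\omega_1\cdot\xi\ge0$. Some limit of rescalings of $u$ equals $-1$ at $\omega_1$. By Lemma \ref{lem:ray}, a further limit of rescalings has the negative ray $\omega_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liouville}]
Suppose that $u$ is not affine. Put $m(r)=\max_{\overline B_r}|u|$ and $\beta=\limsup_{r\to\infty}\log m(r)/\log r$. Theorem \ref{thm:unif} on large balls gives $\beta\ge1+\alpha_0$, so $1<\beta<4/3$.

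We choose P\'olya peaks. Put $\phi(t)=\log m(e^t)-\beta t$, so that $\limsup\phi(t)/t=0$. Given $\delta>0$, take a large $T$ with $\phi(T)\ge-\delta T/4$, and let $t_0$ maximize $\phi(t)-\delta|t-T|$ over $t\ge0$. Since $\phi(t)\le\delta t/4+C_\delta$, we have $t_0\ge T/2$. Moreover $\phi(t)\le\phi(t_0)+\delta|t-t_0|$ for all $t\ge0$.

As $\delta\to0$ and $T\to\infty$, a subsequence of $u(e^{t_0}x)/m(e^{t_0})$ converges to an element of $\cC$ whose modulus is $1$ somewhere on the unit sphere. By Lemma \ref{lem:ray}, some element of $\cC$ has a positive ray $\omega_0$.

Put $c=-\cos L\in(0,1)$. Three applications of Lemma \ref{lem:add}(ii), with alternating signs, give one function having rays $\omega_0,\dots,\omega_3$ of signs $(-1)^j$, consecutive ones at distance $L$. For $q_j=(-1)^j\omega_j$ we have $q_{j+1}=cq_j+e_j$ with $e_j\perp q_j$. We can choose $\xi$ at each step so that $e_j\cdot\omega_0\le0$. Then $q_3\cdot\omega_0\le c^3<c$. So $\dist(\omega_0,\omega_3)<L$, contradicting Lemma \ref{lem:add}(i).
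\end{proof}

\section{The optimal exponent}\label{sec:opt}

We now separate the scales at which the gradient is small from those at which the equation is uniformly elliptic. This is the scheme used in the plane in \cite{ATU}.

\begin{lemma}\label{lem:growth}
Let $|Du|\le1$ in $B_1$. The estimate
\begin{equation}\label{eq:growth}
\sup_{B_r}|Du|\le C\big(r^\alpha+|Du(0)|\big),\qquad0<r\le1,
\end{equation}
holds in each of the following cases.
\begin{itemize}
\item[(i)] $0<\alpha<1/3$, $p\ge p_0(d,\alpha)$ and $u$ is $p$-harmonic. Here $C=C(d,\alpha)$.
\item[(ii)] $\alpha=1/(p-1)$, $|\Delta_pu|\le1$, and $p$-harmonic functions satisfy an interior $C^{1,\alpha'}$ estimate for some $\alpha'>\alpha$. Here $C=C(d,p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there are $u_j$ violating \eqref{eq:growth} with $C=j$, where $p=p_j\to\infty$ in case (i) and $p$ is fixed in case (ii). Let $r_j$ be the largest radius at which
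\[
S_j:=\sup_{B_{r_j}}|Du_j|=j\big(r_j^\alpha+|Du_j(0)|\big).
\]
Then $r_j\to0$. The functions $v_j=(u_j(r_jx)-u_j(0))/(r_jS_j)$ satisfy
\[
|Dv_j|\le\max(1,|x|^\alpha)\ \text{ in }B_{1/r_j},\qquad\sup_{B_1}|Dv_j|=1,\qquad|Dv_j(0)|\le1/j.
\]
In case (ii) we also have $|\Delta_pv_j|\le r_jS_j^{1-p}\le j^{1-p}$.

By Theorem \ref{thm:unif} in case (i), or by (A) in case (ii), a subsequence converges in $C^1_{\rm loc}(\R^d)$. The limit $v$ has $Dv(0)=0$ and $\sup_{B_1}|Dv|=1$, so it is not affine. In case (i) it is infinity harmonic, contrary to Proposition \ref{prop:liouville}. In case (ii) it is $p$-harmonic, and the $C^{1,\alpha'}$ estimate on large balls shows that it is affine.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sharp} and \ref{thm:cpp}]
We show that, in either case of Lemma \ref{lem:growth},
\begin{equation}\label{eq:holder}
|Du(x)-Du(0)|\le C|x|^\alpha\qquad\text{for }x\in B_1,
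\end{equation}
where $C$ may depend on $p$. Let $m=|Du(0)|$ and $r=m^{1/\alpha}$. If $m=0$, this is \eqref{eq:growth}.

If $m>0$, the function $v=(u(rx)-u(0))/(rm)$ satisfies $|Dv(0)|=1$, $|Dv|\le C$ and $|\Delta_pv|\le1$ in $B_1$. By (A), $|Dv|\ge1/2$ on a ball $B_{2c}$ of fixed size. The $W^{2,q}$ estimate then bounds $Dv$ in $C^{0,\alpha}(B_c)$, which gives \eqref{eq:holder} for $|x|\le cr$. For $|x|>cr$ we have $m\le C|x|^\alpha$, and \eqref{eq:holder} follows from \eqref{eq:growth}.

By the gradient bound in (A) and scaling, \eqref{eq:holder} applies around every point of $B_{1/2}$. Case (i) proves Theorem \ref{thm:sharp}. For $p\ge\max(6,p_0(d,1/4))$ we have $1/4>1/(p-1)$, so case (ii) applies and proves Theorem \ref{thm:cpp}.
\end{proof}

\section{Endpoint discussion}\label{sec:disc}

We have not proved that infinity harmonic functions are $C^{1,1/3}$ when $d\ge3$. The constant in Lemma \ref{lem:growth}(i) is independent of $p$, but the constant in Theorem \ref{thm:sharp} is not. The loss occurs in the last proof, where uniform ellipticity is used near a point with nonzero gradient. At such points the only estimate we have that is uniform in $p$ is Theorem \ref{thm:unif}. Improving it requires a version of Theorem \ref{thm:OAI} in which the fitting error grows faster than linearly.

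The thresholds $p_0$ and $p_1$ come from compactness and are not explicit, and our argument does not address the $C^{p'}$ conjecture for intermediate $p$. All our estimates are interior. It would be interesting to extend Theorem \ref{thm:unif} up to the boundary under the Neumann condition of \cite{APSS}.

\end{document}
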